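\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\title{The planar earthmover distance and\\ noncommutative $L^1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This note addresses
the question whether optimal transport in the plane can be modelled by the
trace norm.

We first explain the question and what is known about it.

The earthmover distance between two probability measures is the least cost of
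moving one onto the other. Let $\mathcal P_n$ be the space of probability
measures on the grid $\{0,\dots,n\}^2$ with this distance. A bi-Lipschitz
embedding of $\mathcal P_n$ into a simpler normed space makes the geometry and
the algorithms of that space available for $\mathcal P_n$. One therefore asks
how small the distortion of such an embedding can be.

For commutative $L^1$-spaces the answer is known. Charikar \cite{Ch} and Indyk
and Thaper \cite{IT} embedded $\mathcal P_n$ into $\ell^1$ with distortion
$O(\log n)$. Kislyakov \cite{Ki} had shown in 1975 that the space of
$C^1$-functions of two variables is not a quotient of a commutative
$C^*$-algebra. Naor and Schechtman \cite{NS} gave the quantitative version, a
lower bound of order $\sqrt{\log n}$ for the distortion of $\mathcal P_n$ in
$L^1$. The gap was closed in 2026 by Gartland and Ostrovskii \cite{GO}, who
showed that $\log n$ is the right order. See \cite{GORY} for grids of higher
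dimension.

The trace class is a larger target. It contains $\ell^1$, it does not embed
into $L^1$, and it still admits nontrivial nearest neighbour search
\cite{ANNRW}. Whether a given obstruction to embeddings into $L^1$ survives in
the trace class has to be decided case by case; see \cite{NPS} and the recent
papers \cite{JLW,LWZ}. The lower bounds quoted above come from inequalities
for scalar functions, which are applied to each coordinate of the embedding.
An operator valued function has no such coordinates, and no level sets. To our
knowledge it was not even known whether the distortion of $\mathcal P_n$ in
the trace class is unbounded.

We show that nothing is gained by passing to operators.

\begin{theorem}
\begin{itemize}
\item[i)] The least distortion of an embedding of $\mathcal P_n$ into the
trace class is of order $\log n$. The lower bound holds, with an absolute
constant, in the predual of every von Neumann algebra.
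\item[ii)] The Banach space $C^1([0,1]^2)$ is not isomorphic to a quotient of
any $C^*$-algebra.
\end{itemize}
\end{theorem}

For commutative algebras these are the theorems of Gartland and Ostrovskii and
of Kislyakov.

The proof has a point of resemblance with Puschnigg's work on Fredholm modules over
higher rank groups \cite{Pu}. He needed a rigidity theorem for Schatten ideals.
He obtained it from the results of Bader, Furman, Gelander and Monod
\cite{BFGM} by splitting an operator into sign and modulus, and moving the
problem to the Hilbert space of Hilbert--Schmidt operators. The passage rests
on the following fact, which for general noncommutative $L^p$-spaces goes back
to Raynaud \cite{Ra}.

\begin{theorem}\cite[5.6]{Pu}
For $1<p<\infty$ the Mazur map $T\mapsto\sgn(T)|T|^{p/2}$ is a uniformly
continuous homeomorphism from the unit sphere of the Schatten ideal
$\ell^p(\mathcal H)$ onto that of $\ell^2(\mathcal H)$.
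\end{theorem}

We use signs and square roots for $p=1$, with estimates which we prove directly. They are
applied to the averages of the gradient of an operator valued function over
smaller and smaller triangles. On the Hilbert space side one sees that the
signs of these averages can move only a bounded amount, summed over all
scales. Where the signs do not move, a gradient cannot concentrate. For
functions with values in $\R^d$, this alternative between motion of the sign
and spreading of the mass is due to Ayoush, Stolyarov and Wojciechowski
\cite{ASW}. The new difficulty is that the sign of one partial derivative need
not commute with the modulus of the other. We overcome it by a modified polar
decomposition, Lemma \ref{polar}. The outcome is a Sobolev inequality for
operator valued functions. Playing such an inequality against random test
measures is the strategy of \cite{NS,GO}.

Section 2 fixes the notation and section 3 states the results in full.
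Section 4 collects what we need about the Mazur map, and section 5 contains the
proofs.

\section{The setup}

\subsection{Transportation norms}

Let $G_n=\{0,\dots,n\}^2$, with the Euclidean distance. The real measures on
$G_n$ of total mass zero form a normed space $\mathcal W_n$, with
\begin{equation}
\|\nu\|_W=\sup\Big\{\int\varphi\,d\nu:\ \varphi:G_n\to\R
\text{ is $1$-Lipschitz}\Big\}.
\end{equation}
By Kantorovich duality, the earthmover distance between
$\mu,\mu'\in\mathcal P_n$ is $\|\mu-\mu'\|_W$.

\begin{definition}
A map $F$ from a metric space $(X,d)$ to a normed space has {\bf distortion}
at most $D$ if, after multiplying $F$ by a positive constant,
$$
d(x,y)\le\|F(x)-F(y)\|\le D\,d(x,y)\qquad(x,y\in X).
$$
\end{definition}

\subsection{Noncommutative $L^1$-spaces}

Let $M$ be a von Neumann algebra and let $L^1(M)$, $L^2(M)$ be Haagerup's
spaces \cite{PX}. Both are $M$-bimodules. The first is the predual of $M$,
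with pairing $\tr(ax)$. The second is a Hilbert space, and $\xi\in L^2(M)$
gives a positive element $\xi\xi^*\in L^1(M)$ of trace $\|\xi\|_2^2$. Each
$p\in L^1(M)_+$ has a positive square root in $L^2(M)$. For
$M=\mathcal L(\mathcal H)$ these spaces are the trace class and the
Hilbert--Schmidt class.

For selfadjoint $a\in M$ and $x\in L^1(M)$ we write
$a\circ x=\frac12(ax+xa)$. If $p\ge0$ and $\lambda>0$, then
\begin{equation}\label{amgm}
\pm\,a\circ p\le\tfrac12(\lambda p+\lambda^{-1}apa),
\end{equation}
because $(\lambda\mp a)p(\lambda\mp a)\ge0$. If $\pm x\le p$, then
\begin{equation}\label{jordan}
\pm\,a\circ x\le\tfrac12(p+apa),\qquad \tr(ax)\le\tr(|a|p).
\end{equation}
The first inequality follows from $4\,a\circ x=(1+a)x(1+a)-(1-a)x(1-a)$, and
the second from $a=a_+-a_-$. For $\xi,\zeta\in L^2(M)$ we have
\begin{equation}\label{par}
(\xi+\zeta)(\xi+\zeta)^*\le2\xi\xi^*+2\zeta\zeta^*.
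\end{equation}

\subsection{A tree of triangles}

For $t=1,2,4,\dots$ the lines $x\in t\Z$, $y\in t\Z$ and $x+y\in t\Z$ cut the
plane into closed triangles. We denote this family by $\mathcal D_t$, and call
$t$ the size $s(Q)$ of $Q\in\mathcal D_t$. Any two triangles in
$\mathcal D=\bigcup_t\mathcal D_t$ are nested or have disjoint interiors. The
area of $Q$ is written $|Q|$. In everything that concerns triangles, $\dist$
refers to the maximum norm, so that $Q$ has diameter $s(Q)$.

A function on $G_n$ is always extended to $[0,n]^2$ so as to be affine on each
triangle of $\mathcal D_1$. Its partial derivatives $\partial_1,\partial_2$
are then constant on each of these triangles, where they equal increments of
the function along edges of the grid.

Fix a number $R\ge2000$ which is a power of $4$, and put $\Lambda=2R+2$. The
value of $R$ will be chosen in the proof of Theorem \ref{sobolev}.

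\begin{definition}
Let $B\in\mathcal D$ have size at least $2$. A triangle $Q\in\mathcal D$
contained in $B$ is {\bf deep} in $B$ if
$\dist(Q,\R^2\setminus B)\ge\Lambda s(Q)$. The {\bf children} of $B$ are the
maximal members of the family of those triangles of $\mathcal D$ in $B$ which
are deep in $B$ or have size $1$.
\end{definition}

The children tile $B$ and are smaller than $B$. A child of size at least $2$
is deep.

Let $n\ge2$ be a power of $2$ and let $\Delta$ be the triangle with vertices
$(0,0)$, $(n,0)$, $(0,n)$. Its descendants form a finite tree with root
$\Delta$, whose leaves are the triangles of size $1$ in $\Delta$. We denote by
$\mathcal G_k$ the set of nodes of generation $k$ and of size at least $2$.
Thus $\mathcal G_0=\{\Delta\}$.

\section{Results}

In the sequel $M$ is an arbitrary von Neumann algebra, and the symbols
$\varepsilon_i$ denote independent uniformly distributed signs.

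\begin{theorem}\label{sobolev}
There are absolute constants $R$ and $C$ with the following property. If
$n\ge2$ is a power of $2$, then every $f:G_n\to L^1(M)$ satisfies
\begin{equation}\label{main}
\sum_{k\ge0}\E\,\Big\|\sum_{Q\in\mathcal G_k}\varepsilon_Q\int_Q\partial_jf\,
\Big\|_1\le C\int_\Delta\big(\|\partial_1f\|_1+\|\partial_2f\|_1\big),
\qquad j=1,2.
\end{equation}
\end{theorem}

\begin{theorem}\label{distortion}
There is an absolute constant $c>0$ such that, for all $n\ge2$, every map from
$\mathcal P_n$ to $L^1(M)$ has distortion at least $c\log n$.
\end{theorem}

Since $\ell^1$ is the diagonal of the trace class, the embeddings of
\cite{Ch,IT} show that this is sharp. So Theorem \ref{distortion} contains
Theorem 1.1 i).

\begin{cor}\label{quotient}
The space of probability measures on $[0,1]^2$ with the earthmover distance
has no bi-Lipschitz embedding into $L^1(M)$. Neither $C^1([0,1]^2)$ nor the
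space of Lipschitz functions on $[0,1]^2$ is isomorphic to a quotient of a
$C^*$-algebra.
\end{cor}

\section{The Mazur map at $p=1$}

\subsection{Square roots}

On the positive cone, the Mazur map is the square root
$L^1(M)_+\to L^2(M)$. It turns inequalities into factorizations. Recall that
if $0\le p\le q$, then $p^{1/2}=c\,q^{1/2}$ for a contraction $c\in M$ which
vanishes off the support of $q$. Recall also that an element $\kappa\in M$
compressed to this support is positive if and only if
$q^{1/2}\kappa q^{1/2}$ is positive.

\begin{lemma}\label{douglas}
Let $q,p_i,z,a\in L^1(M)_+$ and $\theta>0$.
\begin{itemize}
\item[i)] If $\sum_ip_i\le q$ and $p_i\le\theta q$ for all $i$, then
$p_i=q^{1/2}\kappa_iq^{1/2}$ with $0\le\kappa_i\le\theta$ and
$\sum_i\kappa_i\le1$.
\item[ii)] If $q=z+a$, then $q^{1/2}=z^{1/2}c+a^{1/2}c'$ with contractions
$c,c'\in M$.
\end{itemize}
\end{lemma}

\begin{proof}
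For i) write $p_i^{1/2}=c_iq^{1/2}$ and take $\kappa_i=c_i^*c_i$. For ii)
write $z^{1/2}=cq^{1/2}$ and $a^{1/2}=c'q^{1/2}$. Then $c^*c+c'^*c'$ is the
support of $q$, and we multiply it on the left by $q^{1/2}$.
\end{proof}

\subsection{The polar decomposition as an extremal problem}

The sign of a selfadjoint $x\in L^1(M)$ maximizes $\tr(hx)$ among selfadjoint
contractions $h$. The loss incurred by another $h$ can be read off on the
Hilbert space side:
\begin{equation}\label{model}
2\big(\|x\|_1-\tr(hx)\big)=\big\|\sgn(x)|x|^{1/2}-h|x|^{1/2}\big\|_2^2
+\tr\big((1-h^2)|x|\big).
\end{equation}
This identity, obtained by expanding the square, is reminiscent of
Theorem 1.2. It says that an almost maximizing $h$ nearly reproduces the image
of $x$ under the Mazur map.

It controls $h$ only on the modulus of $x$, and we shall need control on a
larger positive element. To get it we shrink the set over which we maximize.
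The modulus then appears as a Lagrange multiplier, supplied by the following
standard result.

\begin{theorem}\label{lagrange}\cite[8.3]{Lu}
Let $X$ be a real vector space and $Z$ a normed space ordered by a convex
cone. Let $F:X\to Z$ be convex, and suppose that $-F(k)$ lies in the interior
of the cone for some $k\in X$. If a linear form $\ell$ attains its maximum on
$\{F\le0\}$ at $k_0$, then there is a positive continuous functional $\phi$ on
$Z$ such that $\phi(F(k_0))=0$ and $k_0$ maximizes $\ell-\phi\circ F$ on $X$.
\end{theorem}

\section{Proofs}

We write $p\lesssim q$ if $p\le Cq$ with an absolute constant $C$ that does
not depend on $R$.

\subsection{Geometry of the positive cone}

We first measure how well a finite family $p=(p_i)$ in $L^1(M)_+$ is spread
out. For $t>0$ put
$$
K(t,p)=\inf\Big\{\sum_i\tr z_i+t\tr a:\ a,z_i\in L^1(M)_+,\ p_i\le z_i+a
\text{ for all }i\Big\},
$$
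$$
N(p)=\sum_{l\in\Z}2^{-l}K(4^l,p).
$$
For scalars, $K$ is Peetre's functional for the pair $(\ell^1,\ell^\infty)$.

\begin{lemma}\label{gauge}
\begin{itemize}
\item[i)] $N$ is increasing, subadditive and positively homogeneous, and
$N(p)\le3\sum_i\tr p_i$.
\item[ii)] If the $x_i$ are selfadjoint and $\pm x_i\le p_i$, then
$\E\|\sum_i\varepsilon_ix_i\|_1\le2N(p)$.
\item[iii)] Let the index set be divided into groups $I_B$, and let
$v=(v_B)$ be a family in $L^1(M)_+$ with $\sum_{i\in I_B}p_i\le v_B$ and
$p_i\le v_B/R$ for $i\in I_B$. Then $N(p)\le2R^{-1/2}N(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The first three properties hold for $K(t,\cdot)$, and
$K(t,p)\le\min(1,t)\sum_i\tr p_i$.

ii) We begin as in the easy half of the noncommutative Khintchine inequality
\cite{LP}. Let $u=\sgn(\sum_i\varepsilon_ix_i)$ and $b_i=\E(\varepsilon_iu)$.
Expanding $\E(u-\sum_i\varepsilon_ib_i)^2\ge0$ gives $\sum_ib_i^2\le1$. By
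\eqref{jordan},
$$
\E\Big\|\sum_i\varepsilon_ix_i\Big\|_1=\sum_i\tr(b_ix_i)\le\sum_i\tr(|b_i|p_i).
$$
Write $|b_i|=\sum_{l\ge0}b_{i,l}$, where $b_{i,l}$ is the spectral part of
$|b_i|$ in $(2^{-l-1},2^{-l}]$. Then $b_{i,l}\le2^{-l}$ and
$\sum_ib_{i,l}\le2^{l+1}\sum_ib_i^2\le2^{l+1}$. Whenever $p_i\le z_i+a$ with
$z_i,a\ge0$, it follows that
$$
\sum_i\tr(b_{i,l}p_i)\le2^{-l}\sum_i\tr z_i+2^{l+1}\tr a.
$$
So the left side is at most $2\cdot2^{-l}K(4^l,p)$. Now sum over $l$.

iii) Suppose that $v_B\le z_B+a$ for all $B$, with $z_B,a\ge0$. Apply both
parts of Lemma \ref{douglas} to $q=z_B+a$. With \eqref{par} we get, for
$i\in I_B$,
$$
p_i\le2z_B^{1/2}c\kappa_ic^*z_B^{1/2}+2a^{1/2}c'\kappa_ic'^*a^{1/2}
\le z_i+2a/R,
$$
where $z_i$ denotes the first summand and
$\sum_{i\in I_B}\tr z_i\le2\tr z_B$. Hence $K(t,p)\le2K(t/R,v)$. Since $R$ is
a power of $4$, the claim follows by shifting the index $l$.
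\end{proof}

Next we enlarge a positive element so that it absorbs its conjugates by two
given operators. A {\bf pair} will always be a pair $h=(h_1,h_2)$ of
selfadjoint contractions in $M$. Define positive operators on $L^1(M)$ by
\begin{equation}
\Phi_hx=\tfrac18(h_1xh_1+h_2xh_2),\qquad
\Gamma_h=\sum_{r\ge0}\frac{\Phi_h^r}{(r+1)^2}.
\end{equation}

\begin{lemma}\label{hull}
For $p\ge0$ and $\Gamma=\Gamma_h$,
$$
p\le\Gamma p,\qquad \tr\Gamma p\le2\tr p,\qquad
\Gamma(h_jph_j)\le32\,\Gamma p,\qquad \Gamma(\Gamma p)\le7\,\Gamma p.
$$
\end{lemma}

\begin{proof}
The first inequality is clear, and the second follows from
$\tr\Phi_hp\le\frac14\tr p$. For the third use $h_jph_j\le8\Phi_hp$ and
$(r+1)^{-2}\le4(r+2)^{-2}$. For the last one observe that
$$
\sum_{r+s=m}\frac1{(r+1)^2(s+1)^2}
=\frac1{(m+2)^2}\sum_{r+s=m}\Big(\frac1{r+1}+\frac1{s+1}\Big)^2
\le\frac{7}{(m+1)^2}.\qedhere
$$
\end{proof}

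The dependence of $\Gamma_h$ on $h$ is controlled after taking square roots.

\begin{lemma}\label{compare}
Let $h,h'$ be pairs, $d_j=h_j'-h_j$, and $p\ge0$. There is
$e_0\in L^1(M)_+$ such that
$$
\Gamma_{h'}p\le2\Gamma_hp+e_0,\qquad \Gamma_hp\le2\Gamma_{h'}p+e_0,\qquad
\tr e_0\le\sum_j\tr\big(d_j(\Gamma_hp)d_j\big).
$$
\end{lemma}

\begin{proof}
For a word $\omega=(j_1,\dots,j_r)$ in the letters $1,2$ put
$$
\xi_\omega=8^{-r/2}(r+1)^{-1}h_{j_1}\cdots h_{j_r}\,p^{1/2}\in L^2(M),
$$
and define $\xi'_\omega$ in the same way from $h'$. Then
$\Gamma_hp=\sum_\omega\xi_\omega\xi_\omega^*$, and likewise for $h'$. Let
$\delta_\omega=\xi'_\omega-\xi_\omega$ and
$e_0=2\sum_\omega\delta_\omega\delta_\omega^*$. The two inequalities follow
from \eqref{par}. Moreover $\delta_\emptyset=0$, and
$\delta_{j\omega}=\gamma_\omega(h_j'\delta_\omega+d_j\xi_\omega)$ with
$0<\gamma_\omega\le8^{-1/2}$. Therefore
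$$
\sum_\omega\|\delta_\omega\|_2^2
\le\frac14\sum_{j,\omega}\big(\|\delta_\omega\|_2^2+\|d_j\xi_\omega\|_2^2\big)
=\frac12\sum_\omega\|\delta_\omega\|_2^2
+\frac14\sum_j\tr\big(d_j(\Gamma_hp)d_j\big).
$$
The sum on the left is finite, and the bound for $\tr e_0$ follows.
\end{proof}

\subsection{Rigidity of the polar decomposition}

The next lemma gives a polar decomposition in which the signs $h_j'$ stay as
close as possible to given operators $h_j$. Without the terms containing
$R^{-1}$, its second formula would be \eqref{model}.

\begin{lemma}\label{polar}
Let $h$ be a pair and let $x_1,x_2\in L^1(M)$ be selfadjoint. There are a pair
$h'$ and $y_1,y_2\in L^1(M)_+$ such that, with $d_j=h_j'-h_j$ and
$w=\Gamma_h(y_1+y_2)$,
\begin{equation}\label{pol1}
x_j=h_j'\circ y_j+R^{-1}d_j\circ w\qquad(j=1,2),
\end{equation}
\begin{equation}\label{pol2}
2\sum_j\tr(d_jx_j)=\sum_j\Big[\tr\big((1-h_j^2)y_j\big)+\tr(d_jy_jd_j)
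+R^{-1}\tr(d_jwd_j)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma^*:M\to M$ be the adjoint of $\Gamma=\Gamma_h$. It is positive and
$\Gamma^*1\le2$. For selfadjoint $k_1,k_2\in M$ put
$$
F_j(k)=k_j^2+R^{-1}\Gamma^*\big((k_1-h_1)^2+(k_2-h_2)^2\big)-1.
$$
These maps are operator convex. For $y\in L^1(M)_+$ the function
$k\mapsto\tr(yF_j(k))$ is weak$^*$ lower semicontinuous, because up to a
constant it is a sum of squares of norms in $L^2(M)$. Hence the set
$\{F_1\le0,\ F_2\le0\}$ is weak$^*$ compact. It consists of pairs, and
$$
F_j\big(\tfrac34h\big)\le\tfrac9{16}+\tfrac1{4R}-1<0.
$$
Let $h'$ maximize $\sum_j\tr(k_jx_j)$ on this set. By Theorem \ref{lagrange}
there are positive $\phi_1,\phi_2\in M^*$ such that $\phi_j(F_j(h'))=0$, and
such that $h'$ maximizes $\sum_j\tr(k_jx_j)-\frac12\sum_j\phi_j(F_j(k))$ among
all selfadjoint $k_1,k_2$. Differentiating at $h'$ gives the identity
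$$
x_j=h_j'\circ\phi_j+R^{-1}d_j\circ\Gamma(\phi_1+\phi_2)
$$
in the bimodule $M^*$. Here $\Gamma$ acts on $M^*$ by the same norm convergent
series as on $L^1(M)$.

Let $y_j$ be the normal part of $\phi_j$. Taking normal parts is a contractive
bimodule map, and $0\le y_j\le\phi_j$ \cite[III.2]{Ta}. This yields
\eqref{pol1} and $\tr(y_jF_j(h'))=0$. Summing the latter over $j$, we get
\begin{equation}\label{slack}
\sum_j\tr(h_j'^2y_j)=\sum_j\tr y_j-R^{-1}\sum_j\tr(d_jwd_j).
\end{equation}
On the other hand $d_jh_j'+h_j'd_j=h_j'^2-h_j^2+d_j^2$, so that \eqref{pol1}
gives
$$
2\tr(d_jx_j)=\tr\big((h_j'^2-h_j^2+d_j^2)y_j\big)+2R^{-1}\tr(d_jwd_j).
$$
Summing over $j$ and inserting \eqref{slack} proves \eqref{pol2}.
\end{proof}

From now on $n\ge2$ is a power of $2$ and $f:G_n\to L^1(M)$ takes selfadjoint
values. We put
$$
m_j(Q)=\int_Q\partial_jf,\qquad
V=\int_\Delta\big(\|\partial_1f\|_1+\|\partial_2f\|_1\big).
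$$
Clearly $m_j(B)$ is the sum of the $m_j(Q)$ over the children $Q$ of $B$. The
fact that we are dealing with a gradient enters only through the next lemma.

\begin{lemma}\label{curl}
Let $Q_0$ be a child of $B$ of size at least $2$, and let $j\in\{1,2\}$. There
are numbers $a_Q\in[0,1]$ and $b_Q,c_Q\in[-1/R,1/R]$, indexed by the children
of $B$, such that $a_{Q_0}\ge\frac12$ and
$$
\sum_Qa_Q\,m_j(Q)=\sum_Q\big(b_Q\,m_1(Q)+c_Q\,m_2(Q)\big).
$$
\end{lemma}

\begin{proof}
By symmetry we may take $j=1$. Let $s=s(Q_0)$ and $t=2s$. The set $U$ of
points within distance $\Lambda s$ of $Q_0$ lies in $B$, since $Q_0$ is deep.
The triangle of $\mathcal D_t$ containing $Q_0$ lies in $B$ and is not deep,
by maximality of $Q_0$. So every point of $U$ is at distance less than
$(3\Lambda+2)s<4\Lambda s$ from $\R^2\setminus B$. Consequently every child
which meets $U$ has size at most $t$, and lies in a triangle of
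$\mathcal D_t$.

After a translation by a vector of $t\Z^2$ we have $Q_0\subset[0,t]^2$. Let
$\psi$ be affine on each triangle of $\mathcal D_t$, with
$\psi(it,lt)=t\,\alpha(i)\beta(l)$ for $i,l\in\Z$, where
$$
\alpha(i)=\Big(1-\frac{|i|}R\Big)_+,\qquad
\beta(l)=\begin{cases}0&l\le0,\\ \big(1-\frac{l-1}R\big)_+&l\ge1.\end{cases}
$$
The support of $\psi$ lies in $[-Rt,Rt]\times[0,(R+1)t]\subset U$. So $\psi$
vanishes on the boundary of $B$, and its gradient is constant on every child
of $B$. On each triangle of $\mathcal D_t$, the derivative $\partial_1\psi$
has the form $(\alpha(i+1)-\alpha(i))\beta(l)$ and $\partial_2\psi$ has the
form $\alpha(i)(\beta(l+1)-\beta(l))$. Hence $|\partial_1\psi|\le1/R$ and
$-1/R\le\partial_2\psi\le1$ everywhere, while $\partial_2\psi\ge1-1/R$ on
$[0,t]^2$.

The vector field $(\partial_2\psi,-\partial_1\psi)$ is divergence free, so
that
$$
\int_B\big(\partial_2\psi\,\partial_1f-\partial_1\psi\,\partial_2f\big)=0.
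$$
Take for $a_Q$, $b_Q$, $c_Q$ the values on $Q$ of $(\partial_2\psi)_+$,
$(\partial_2\psi)_-$, $\partial_1\psi$.
\end{proof}

We now combine the two lemmas. The result says that the $m_j(Q)$ have positive
majorants which, up to summable errors, spread out from each generation to the
next.

\begin{prop}\label{spread}
There are elements $w(Q),e(Q),\sigma(Q)\in L^1(M)_+$, indexed by the nodes of
the tree, and an absolute constant $C_1$ independent of $R$, with the
following properties.
\begin{itemize}
\item[i)] $\pm m_j(Q)\le18w(Q)+e(Q)$ for all $Q$ and $j$.
\item[ii)] Let $s(B)\ge2$ and $v(B)=C_1(w(B)+R\,\sigma(B))$. Then
$\sum_Qw(Q)\le v(B)$, the sum being over the children of $B$, and
$w(Q)\le v(B)/R$ for every child $Q$ of size at least $2$.
\item[iii)] $\tr w(\Delta)+\sum_Q\big(\tr e(Q)+\tr\sigma(Q)\big)\lesssim RV$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Construction.} We attach a pair $h(Q)$ to every node, working down from
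the root. Given $Q$, let $h$ be the pair attached to its parent, or $h=(0,0)$
if $Q=\Delta$. Apply Lemma \ref{polar} to $h$ and $x_j=m_j(Q)$. This gives
$h(Q)=h'$ and elements $y_j=y_j(Q)$, $d_j=d_j(Q)$, $w=w(Q)$. Write
$y(Q)=y_1+y_2$ and
$$
g(Q)=\sum_j\tr\big(d_jm_j(Q)\big).
$$
By \eqref{pol2} we have $g(Q)\ge0$. Since the $m_j$ are additive, the sum of
these numbers telescopes:
\begin{equation}\label{gain}
\sum_Qg(Q)=\sum_{Q\text{ leaf}}\ \sum_j\tr\big(h_j(Q)m_j(Q)\big)\le V.
\end{equation}
Let $e_0$ be given by Lemma \ref{compare} for $h$, $h'$ and $p=y(Q)$, and put
$$
e(Q)=e_0+\sum_j\Big[(1-h_j^2)y_j(1-h_j^2)+R\,d_jy_jd_j+d_jwd_j\Big].
$$
By \eqref{pol2}, $\tr e(Q)\le4Rg(Q)$. At the root $\Gamma_h$ is the identity,
and \eqref{pol2} shows that $\tr w(\Delta)\le2g(\Delta)$. For a node $B$ let
$e_*(B)$ be the sum of the $e(Q)$ over its children, and put
$$
\sigma(B)=\Gamma_{h(B)}\big(e(B)+e_*(B)\big).
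$$
Now iii) follows from \eqref{gain} and Lemma \ref{hull}.

{\it Estimates at one node.} We keep the notation $h,y_j,d_j,w$ for the node
$Q$. By \eqref{pol1},
$$
m_j(Q)=h_j\circ y_j+r_j(Q),\qquad r_j(Q)=d_j\circ y_j+R^{-1}d_j\circ w.
$$
Apply \eqref{amgm} to the two terms of $r_j(Q)$, with $\lambda=1/R$ and
$\lambda=1$ respectively. Since $y_j\le w$, we get
\begin{equation}\label{rest}
\pm r_j(Q)\le R^{-1}w(Q)+e(Q).
\end{equation}
By Lemma \ref{hull} we have $h_jy_jh_j\le32w$, so that \eqref{amgm} gives
$\pm h_j\circ y_j\le17w$. This proves i). Furthermore
$$
2\,h_j\circ(h_j\circ y_j)=h_j^2\circ y_j+h_jy_jh_j\ge y_j-(1-h_j^2)\circ y_j,
$$
and \eqref{amgm} with $\lambda=1$ yields
\begin{equation}\label{recover}
y_j\le4\,h_j\circ(h_j\circ y_j)+e(Q).
\end{equation}

{\it Sums over children.} Fix $B$ with $s(B)\ge2$. From here on $h=h(B)$ and
$\Gamma=\Gamma_h$, sums over $Q$ run over the children of $B$, and
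$$
w_*=\sum_Qw(Q)=\Gamma\Big(\sum_Qy(Q)\Big),\qquad e_*=e_*(B).
$$
Note that $\Gamma w_*\le7w_*$. We claim that, if $0\le a_Q\le1$ and
$\pm\sum_Qa_Qm_j(Q)\le p$, then
\begin{equation}\label{claim}
\sum_Qa_Q\,\Gamma y_j(Q)\le66\,\Gamma p+\frac{462}R\,w_*+67\,\Gamma e_*.
\end{equation}
Indeed, put $q=p+R^{-1}w_*+e_*$. By \eqref{rest} we have
$\pm\sum_Qa_Q\,h_j\circ y_j(Q)\le q$. So \eqref{recover} and \eqref{jordan}
give
$$
\sum_Qa_Qy_j(Q)\le2(q+h_jqh_j)+e_*.
$$
Applying $\Gamma$ and using Lemma \ref{hull}, we obtain \eqref{claim}.

First use \eqref{claim} with all $a_Q=1$. By i) we may take $p=18w(B)+e(B)$.
Sum over $j$ and recall that $924/R\le\frac12$. This gives
$$
w_*\lesssim\Gamma w(B)+\sigma(B).
$$
The element $w(B)$ was formed with the pair of the parent of $B$, whereas
$\Gamma$ is formed with the pair of $B$ itself. By Lemma \ref{compare},
$$
w(B)\le2\Gamma y(B)+e(B),\qquad \Gamma y(B)\le2w(B)+e(B).
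$$
Hence $\Gamma w(B)\le14\,\Gamma y(B)+\Gamma e(B)\le28w(B)+15\,\Gamma e(B)$,
and therefore
\begin{equation}\label{total}
w_*\lesssim w(B)+\sigma(B).
\end{equation}

Finally let $Q_0$ be a child of size at least $2$, and use \eqref{claim} with
the numbers $a_Q$ of Lemma \ref{curl}. By that lemma and i), we may take
$p=\frac2R(18w_*+e_*)$. Since $a_{Q_0}\ge\frac12$, summing over $j$ gives
$$
w(Q_0)\lesssim R^{-1}w_*+\Gamma e_*\lesssim R^{-1}\big(w(B)+R\,\sigma(B)\big).
$$
Together with \eqref{total} this proves ii).
\end{proof}

\subsection{Embeddings of the earthmover distance}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Treating real and imaginary parts separately, we may assume that $f$ is
selfadjoint. Fix a power $R$ of $4$ with $R\ge\max(2000,16C_1^2)$, and let
$N_k=N\big((w(Q))_{Q\in\mathcal G_k}\big)$. Every member of $\mathcal G_{k+1}$
has its parent in $\mathcal G_k$. By Proposition \ref{spread} ii) and Lemma
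\ref{gauge} i) and iii),
$$
N_{k+1}\le2R^{-1/2}N\big((v(B))_{B\in\mathcal G_k}\big)
\le\tfrac12N_k+\tfrac32R\sum_{B\in\mathcal G_k}\tr\sigma(B).
$$
Also $N_0\le3\tr w(\Delta)$. Summing over $k$ and using Proposition
\ref{spread} iii), we find $\sum_kN_k\lesssim R^2V$. By Proposition
\ref{spread} i) and Lemma \ref{gauge} i) and ii),
$$
\E\Big\|\sum_{Q\in\mathcal G_k}\varepsilon_Qm_j(Q)\Big\|_1
\le36N_k+6\sum_{Q\in\mathcal G_k}\tr e(Q).
$$
Summing once more over $k$ proves \eqref{main}.
\end{proof}

From now on $R$ and $\Lambda$ are absolute constants. It remains to find test
measures of large norm. For a node $Q$, let $\nu_Q\in\mathcal W_n$ be defined
by
$$
\int\varphi\,d\nu_Q=\int_Q\partial_1\varphi\qquad(\varphi:G_n\to\R).
$$

\begin{lemma}\label{tests}
Let $S=8(\Lambda+1)$. There are an absolute constant $c_1>0$ and subsets
$\mathcal G_k'\subset\mathcal G_k$ such that, for every choice of signs,
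$$
\sum_k\Big\|\sum_{Q\in\mathcal G_k'}\varepsilon_Q\nu_Q\Big\|_W
\ge c_1n^2\log_2(n/S).
$$
\end{lemma}

\begin{proof}
Let $s(B)\ge2$, let $x\in B$ and put $\rho(x)=\dist(x,\R^2\setminus B)$. If
$t\ge1$ is a power of $2$ with $(\Lambda+1)t\le\rho(x)$, then a triangle of
$\mathcal D_t$ containing $x$ is deep in $B$. As all children have size at
least $1$, it follows that in every case
\begin{equation}\label{size}
x\text{ lies in a child of size greater than }\frac{\rho(x)}{2(\Lambda+1)}.
\end{equation}
In particular
$$
\sum_{Q\text{ child of }B}\frac{|Q|}{|B|}\log_2\frac{s(B)}{s(Q)}
\le\frac1{|B|}\int_B\log_2\frac{2(\Lambda+1)s(B)}{\rho(x)}\,dx=:\kappa.
$$
The number $\kappa$ is finite, and by scaling it does not depend on $B$.

Call a node large if its size is at least $S$. Let $\lambda(B)|B|$ be the sum
of the areas of the large nodes among $B$ and its descendants. Then
$\lambda(B)\ge\kappa^{-1}\log_2(s(B)/S)$, by induction on the size. This is
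trivial if $B$ is not large, and otherwise
$$
\lambda(B)=1+\sum_{Q\text{ child of }B}\frac{|Q|}{|B|}\lambda(Q)
\ge1+\kappa^{-1}\big(\log_2(s(B)/S)-\kappa\big).
$$
For $B=\Delta$ we obtain
\begin{equation}\label{area}
\sum_{B\text{ large}}|B|\ge\frac{n^2}{2\kappa}\log_2(n/S).
\end{equation}

Every triangle $B$ contains a point with $\rho(x)\ge s(B)/4$. By \eqref{size},
a large $B$ therefore has a child $Q_B$ of size $s>s(B)/S\ge1$. This child is
deep, and $|Q_B|\ge|B|/S^2$. It lies in a lattice square
$[a,a+s]\times[b,b+s]$. The function
$$
\varphi_B(x)=\big(2s-\|x-(a+2s,b)\|_\infty\big)_+
$$
is $1$-Lipschitz and equals $x_1-a$ on $Q_B$. Its support is within distance
$4s$ of $Q_B$, hence in the interior of $B$.

Let $\mathcal G_0'=\emptyset$ and let $\mathcal G_{k+1}'$ consist of the $Q_B$
with $B\in\mathcal G_k$ large. For these $B$ the functions $\varphi_B$ have
disjoint supports, so that $\sum_B\varepsilon_{Q_B}\varphi_B$ is
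$1$-Lipschitz. Testing against its restriction to $G_n$ gives
$$
\Big\|\sum_{Q\in\mathcal G_{k+1}'}\varepsilon_Q\nu_Q\Big\|_W
\ge\sum_B|Q_B|\ge S^{-2}\sum_B|B|.
$$
Now sum over $k$ and use \eqref{area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}]
The spaces $\mathcal P_n$ increase with $n$, and a distortion is at least $1$.
So we may assume that $n$ is a power of $2$ and that $n\ge S^2$. Let
$F:\mathcal P_n\to L^1(M)$ have distortion at most $D$.

We first pass to linear maps by the usual differentiation argument. The set
$\mathcal P_n$ is convex and has nonempty interior in an affine space with
direction $\mathcal W_n$. Let $\mathcal B_r$ be the ball of radius $r$ in
$\mathcal W_n$, and take $r$ so large that
$\operatorname{vol}\mathcal B_{r+1}\le2\operatorname{vol}\mathcal B_r$. After
translating and rescaling, we may assume that $F$ is defined on
$\mathcal B_{r+2}$ and satisfies
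$$
\|x-x'\|_W\le\|F(x)-F(x')\|_1\le D\|x-x'\|_W.
$$
Convolve $F$ with a smooth probability density supported in
$\mathcal B_{1/(4D)}$. The resulting map is smooth and $D$-Lipschitz on
$\mathcal B_{r+1}$, and it differs from $F$ by at most $\frac14$. Let
$T_x:\mathcal W_n\to L^1(M)$ be its derivative at $x$, so that $\|T_x\|\le D$.
For $x\in\mathcal B_r$ and $\|\nu\|_W=1$ we have
$\int_0^1\|T_{x+t\nu}\,\nu\|_1\,dt\ge\frac12$. Integrating over
$x\in\mathcal B_r$ gives
\begin{equation}\label{linear}
\frac1{\operatorname{vol}\mathcal B_{r+1}}\int_{\mathcal B_{r+1}}
\|T_x\nu\|_1\,dx\ge\frac14\|\nu\|_W\qquad(\nu\in\mathcal W_n).
\end{equation}

For fixed $x$, apply Theorem \ref{sobolev} to $f(z)=T_x(\delta_z-\delta_0)$,
$z\in G_n$. Here $\|\partial_jf\|_1\le D$ and $\int_Q\partial_1f=T_x\nu_Q$. By
Jensen's inequality, omitting terms of a random sum does not increase its
expected norm. Hence
$$
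\sum_k\E\,\Big\|T_x\sum_{Q\in\mathcal G_k'}\varepsilon_Q\nu_Q\Big\|_1
\le CDn^2.
$$
Average over $x\in\mathcal B_{r+1}$, and use \eqref{linear} and Lemma
\ref{tests}. We get $\frac14c_1\log_2(n/S)\le CD$. Since $n\ge S^2$, the
theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quotient}]
Up to scaling, every $\mathcal P_n$ is an isometric subset of the space of
probability measures on $[0,1]^2$. This gives the first assertion.

Let $X$ be either of the two function spaces, normed by the sum of the
supremum norm and the Lipschitz constant. Consider a real measure $\nu$ of
total mass zero on $\frac1nG_n$, with its transportation norm $\|\nu\|_W$ for
the distance of $[0,1]^2$. A $1$-Lipschitz function on $\frac1nG_n$ can be
extended to the plane, normalized to vanish at the origin, and smoothed. It
follows that $\|\nu\|_{X^*}\le\|\nu\|_W\le3\|\nu\|_{X^*}$. So all the spaces
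$\mathcal P_n$ embed into $X^*$ with distortion at most $3$.

If $X$ were isomorphic to a quotient of a $C^*$-algebra $A$, then $X^*$ would
be isomorphic to a subspace of $A^*=L^1(A^{**})$. This contradicts Theorem
\ref{distortion}.
\end{proof}

\end{document}
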